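\documentclass[12pt]{article}
\usepackage{enumerate,amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{problem}[theorem]{Problem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\G}{\mathbf{G}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\M}{\mathcal{M}_{1,\geqslant p}}
\newcommand{\st}{\mathrm{st}}

\title{$1$-independent percolation in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A random subgraph of a graph $G$ is \emph{$1$-independent} if its restrictions to disjoint vertex sets are independent. Let $p_{1,c}(G)$ be the edge-probability above which every such subgraph has an infinite component. Day, Falgas-Ravry and Hancock proved that $p_{1,c}(\Z^d)\geqslant 4-2\sqrt3=0.5358\ldots$ for all $d\geqslant2$. We show that their bound is asymptotically exact:
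\[p_{1,c}(\Z^d)=4-2\sqrt3+O(d^{-1/50}).\]
This solves a problem of Balister and Bollob\'as and proves a conjecture of Falgas-Ravry and Pfenninger. The best previous upper bound on the limit was $0.5847$.

We also show that every $1$-independent subgraph of the hypercube $Q_n$ with fixed edge-probability $p>1/2$ has a giant component with high probability, which is best possible. The lower bound on the order of this component conjectured by Falgas-Ravry and Pfenninger holds if and only if $p>4-2\sqrt3$.
\end{abstract}

\section{Introduction}

\subsection{$1$-independent measures and critical probabilities}
Let $G$ be a locally finite connected graph and $\mu$ a probability measure on its spanning subgraphs. We write $\G_\mu$ for the random subgraph with law $\mu$. Its edges are \emph{open}, and the other edges of $G$ are \emph{closed}.

\begin{definition}
The measure $\mu$ is \emph{$1$-independent}, or a \emph{$1$-ipm}, if the induced subgraphs $\G_\mu[A]$ and $\G_\mu[B]$ are independent whenever $A,B\subseteq V(G)$ are disjoint. Let $\M(G)$ be the set of $1$-ipms under which every edge is open with probability at least $p$. For infinite $G$, let $p_{1,c}(G)$ be the infimum of those $p$ for which $\G_\mu$ almost surely has an infinite component for every $\mu\in\M(G)$.
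\end{definition}

Such measures are the usual output of renormalisation arguments, and bounds on $p_{1,c}$ are what make those arguments effective~\cite{BBW}. Adding vertices or edges to $G$ cannot increase $p_{1,c}(G)$, so the sequence $p_{1,c}(\Z^d)$ converges. The following problem was posed in 2012.

\begin{problem}[Balister and Bollob\'as~\cite{BB}]\label{prob:BB}
Determine $\lim_{d\to\infty}p_{1,c}(\Z^d)$.
\end{problem}

\subsection{Previous work in high dimensions}
Balister, Bollob\'as and Walters~\cite{BBW} proved that
\begin{equation}\label{eq:BBW}
p_{1,c}(\Z^2)\leqslant 0.8639,
\end{equation}
and Balister and Bollob\'as~\cite{BB} noted that $p_{1,c}(G)\geqslant1/2$ for every $G$. Day, Falgas-Ravry and Hancock~\cite{DFH} constructed non-percolating measures which show that
\begin{equation}\label{eq:DFH}
p_{1,c}(\Z^d)\geqslant p_0:=4-2\sqrt3\qquad\text{for all }d\geqslant2.
\end{equation}

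Falgas-Ravry and Pfenninger~\cite{FP} proved that $p_{1,c}(\Z^2\times K_n)\to p_0$, and that $K_n$ may be replaced by suitable pseudorandom graphs. They conjectured that it may also be replaced by the hypercube $Q_n$, which would solve Problem~\ref{prob:BB}. They further conjectured that for fixed $p>1/2$ and any $\mu\in\M(Q_n)$, there is with high probability a component of order at least $(\theta-o(1))2^n$, where
\[\theta=\theta(p):=\frac{1+\sqrt{2p-1}}{2}.\]
This would be optimal. Indeed, Newman's two-state measure colours each vertex Red with probability $\theta$ and Blue otherwise, and opens the monochromatic edges.

The best upper bound for Problem~\ref{prob:BB} so far is $0.5847$, due to Balister, Johnston, Savery and Scott~\cite{BJSS}. They also introduced the infimum $p_{\mathrm{giant}}$ of those $p$ for which every $\mu\in\M(Q_n)$ has a component of order $\Omega(2^n)$ with high probability, and showed that $1/2\leqslant p_{\mathrm{giant}}\leqslant0.5847$. For positively associated measures the picture is quite different: K\"ohler-Schindler and Sulser~\cite{KS} showed that the critical probability in $\Z^d$ is then $O(1/d)$.

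\subsection{Our contributions}
Our main result is an upper bound that asymptotically matches~\eqref{eq:DFH}.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that for all $d\geqslant2$,
\[4-2\sqrt3\leqslant p_{1,c}(\Z^d)\leqslant p_{1,c}(\Z^2\times Q_{d-2})\leqslant 4-2\sqrt3+Cd^{-1/50}.\]
In particular $\lim_{d\to\infty}p_{1,c}(\Z^d)=4-2\sqrt3$.
\end{theorem}

This solves Problem~\ref{prob:BB} and proves the first of the two conjectures above. We do not settle the stronger conjecture of~\cite{FP} that $p_{1,c}(\Z^d)=4-2\sqrt3$ for some finite $d$.

Next we decide the conjecture on the largest component for every value of $p$. It turns out to be true precisely when $p>p_0$.

\begin{theorem}\label{thm:size}
Fix $p\in(1/2,1]$.
\begin{enumerate}[(i)]
\item If $p>4-2\sqrt3$, then for every $\mu\in\M(Q_n)$, with high probability $\G_\mu$ has a component of order at least $(\theta-o(1))2^n$.
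\item If $p\leqslant4-2\sqrt3$, then for some $\mu\in\M(Q_n)$, with high probability every component of $\G_\mu$ has order at most
\[\Bigl(\tfrac12+(\sqrt2-1)\sqrt{2p-1}+o(1)\Bigr)2^n.\]
\end{enumerate}
\end{theorem}

Finally, we show that a giant component is still present below $p_0$.

\begin{theorem}\label{thm:giant}
For every $p>1/2$ there is $c>0$ such that for every $\mu\in\M(Q_n)$, with high probability $\G_\mu$ has a component of order at least $c2^n$. Hence $p_{\mathrm{giant}}=1/2$.
\end{theorem}

\subsection{Organisation of the paper}
In $K_n$, edge density above $1/2$ already forces a component containing most of the vertices. Nothing of the kind is true in $Q_n$, and this is the obstacle to extending~\cite{FP}. We get around it by counting $2$-connected blocks in subcubes (Section~\ref{sec:blocks}). In Section~\ref{sec:dominant} we deduce that for nearly every vertex $w$, one component contains most of the neighbours of $w$.

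Section~\ref{sec:colouring} is the heart of the proof. We show that attachment to such a component can be tested using only part of the coordinate directions. Different vertices can use different directions, so their attachments are nearly independent. Locally, an arbitrary $1$-ipm therefore obeys the same inequalities as one arising from independent vertex colours. We apply these inequalities to a $4$-cycle in Section~\ref{sec:upper} to prove Theorem~\ref{thm:main}. Theorems~\ref{thm:size} and~\ref{thm:giant} are proved in Section~\ref{sec:cube}, and Section~\ref{sec:open} lists some open problems.

We take three ideas from~\cite{FP}: the division of vertices into Red, Blue and uncoloured ones, the inequality which singles out $p_0$, and renormalisation by majority components. The use of isoperimetry to join up pieces of a random subgraph of the cube goes back to Ajtai, Koml\'os and Szemer\'edi~\cite{AKS}.

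\subsection{Notation and tools}
We identify the vertex set $V$ of $Q_n$ with $\mathbb F_2^n$, with standard basis $e_1,\dots,e_n$. For $I\subseteq[n]$, let $V_I$ be the span of $\{e_i:i\in I\}$, and set
\[V_I^*:=V_I\setminus\{0\},\qquad N_I(w):=\{w+e_i:i\in I\},\qquad N(w):=N_{[n]}(w).\]
We abbreviate $\G_\mu$ to $\G$. `With high probability' (whp) means with probability tending to $1$ as $n\to\infty$, uniformly in $\mu$. Note that under a $1$-ipm, the subgraphs induced by any family of disjoint vertex sets are mutually independent.

We use the following standard results.
\begin{itemize}
\item (Hoeffding~\cite{Hoe}.) The average of $m$ independent $[0,1]$-valued random variables is more than $t$ below its mean with probability at most $e^{-2mt^2}$.
\item (Chernoff bound~\cite[Theorem 2.10]{JLR}.) A hypergeometric random variable with mean $\lambda$ deviates from $\lambda$ by at least $t$ with probability at most $2e^{-t^2/(2\lambda+t)}$.
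\item (Harper~\cite{Har}.) An $m$-vertex subgraph of $Q_n$ has at most $\frac m2\log_2m$ edges.
\item (Talagrand~\cite{Tal}.) There is an absolute constant $c_0>0$ such that every $A\subseteq V$ of density $\alpha=|A|/2^n\in(0,1)$ satisfies
\begin{equation}\label{eq:Tal}
2^{-n}\sum_{v\notin A}\sqrt{|N(v)\cap A|}\geqslant c_0\,\alpha(1-\alpha)\sqrt{\log\frac1{\alpha(1-\alpha)}}.
\end{equation}
\end{itemize}

\section{Large blocks in subcubes}\label{sec:blocks}
Fix an integer $L\geqslant4$ and put $s:=n^{L+1}$. The two lemmas of this section are deterministic, and hold for every spanning subgraph $\G$ of $Q_n$.

A \emph{block} of a graph is a maximal $2$-connected subgraph or a bridge. The blocks partition the edge set, and the sum of $|V(B)|-1$ over all blocks $B$ is the number of edges in a spanning forest. Call a block \emph{large} if it has at least $s$ vertices.

For $w\in V$ and $I\subseteq[n]$, let $B(w,I)$ be the set of vertices other than $w$ which share a large block of $\G[w+V_I]$ with $w$. An open edge from $w$ to $N_I(w)$ is \emph{stray} if it lies in no large block of $\G[w+V_I]$. Let $\st(w,I)$ be the number of such edges. Every other open edge from $w$ to $N_I(w)$ ends in $B(w,I)$.

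\begin{lemma}\label{lem:stray}
For every $I\subseteq[n]$ we have $\sum_{w\in V}\st(w,I)\leqslant2^{n+1}\log_2s$.
\end{lemma}
\begin{proof}
A block with $m<s$ vertices has at most $\frac m2\log_2m\leqslant(m-1)\log_2s$ edges. So in each coset of $V_I$, at most $2^{|I|}\log_2s$ open edges lie outside the large blocks. Each is counted at both of its ends.
\end{proof}

\begin{definition}
A \emph{patch} is a set $Y$ of at most $L$ vertices inducing a connected subgraph of $Q_n$. A set $I\subseteq[n]$ is \emph{transversal} to $Y$ if the vertices of $Y$ agree in every coordinate in $I$.

We say that $I$ \emph{splits} $Y$ if it is transversal to $Y$ and there are $w,w'$ in the same component of $\G[Y]$, possibly with $w=w'$, such that some vertex of $B(w,I)$ and some vertex of $B(w',I)$ lie in different components of $\G[Y+V_I^*]$.
\end{definition}

\begin{lemma}\label{lem:split}
Let $I$ be transversal to a patch $Y$. Then $I$ splits $Y+u$ for at most $L2^n/(s-1)$ vectors $u\in V$.
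\end{lemma}
\begin{proof}
By summing over the cosets of $V_I$, it suffices to show that there are at most $L2^{|I|}/(s-1)$ such $u$ in $V_I$. The set $Y+V_I$ is partitioned into \emph{layers} $w+V_I$ with $w\in Y$, and also into \emph{columns} $Y+u$ with $u\in V_I$. Each layer meets each column in one vertex.

Define a multigraph $\Gamma$ whose vertices are the large blocks of the graphs $\G[w+V_I]$, $w\in Y$. There are at most $L2^{|I|}/(s-1)$ of them. Suppose $I$ splits $Y+u$. Then two of these blocks, $B_u$ and $B_u'$, meet the same component of $\G[Y+u]$, but lie in different components once the column $Y+u$ is deleted from $\G[Y+V_I]$. Choose one such pair and join it by an edge of $\Gamma$ labelled $u$.

Suppose the edge labelled $u$ lies on a cycle of $\Gamma$, and delete the column $Y+u$. Every large block loses at most one vertex, so it stays connected. For any other label $u'$, the blocks $B_{u'}$ and $B'_{u'}$ are still joined inside the column $Y+u'$. The rest of the cycle therefore connects $B_u$ to $B_u'$, a contradiction. Hence $\Gamma$ is a forest, and the bound follows.
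\end{proof}

\section{Dominant components}\label{sec:dominant}
From now on we also fix $\delta>0$, and let $p\geqslant1/2+\delta$ and $\mu\in\M(Q_n)$. We assume that $n$ is large in terms of $\delta$ and $L$. Implicit constants depend only on $\delta$ and $L$. Put
\[\ell:=\lfloor n^{1/50}\rfloor,\qquad k:=\lfloor n/\ell^8\rfloor\geqslant n^{0.84}/2.\]

\subsection{Cells and windows}
We shall choose $\ell^8$ disjoint $k$-subsets of $[n]$, called \emph{cells}, and group them into $\ell^5$ disjoint \emph{windows}, each the union of $\ell^3$ cells. For $S,X\subseteq J\subseteq[n]$, say that $S$ \emph{samples $X$ well in $J$} if
\begin{equation}\label{eq:sample}
\left|\frac{|X\cap S|}{|S|}-\frac{|X|}{|J|}\right|\leqslant\frac1\ell\cdot\frac{|X|}{|J|}+n^{-2/3}.
\end{equation}
The right-hand side is at most $2/\ell$. For $w\in V$, let $U_w$ be the event that both of the following hold.
\begin{enumerate}[(a)]
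\item Every window samples well in $[n]$ the set of directions of the open edges at $w$, and also the set $\{i:w+e_i\in K\}$ for each component $K$ of $\G$.
\item For every window $I$, every cell in $I$ samples well in $I$ the set $\{i\in I:w+e_i\in K\}$ for each component $K$ of $\G[w+V_I^*]$.
\end{enumerate}

\begin{lemma}\label{lem:windows}
The cells and windows can be chosen so that $\sum_{w\in V}\Pp(U_w^c)\leqslant n^{-11}2^n$.
\end{lemma}
\begin{proof}
Choose them uniformly at random, independently of $\G$. Each window is a uniformly random subset of $[n]$ of its size, and given a window, each of its cells is a uniformly random $k$-subset of it. Fix $\G$ and $w$. There are at most $n^2$ conditions to check with $X\neq\emptyset$. For each, apply the Chernoff bound with $\lambda=|S||X|/|J|$ and $t=\lambda/\ell+|S|n^{-2/3}$. As $\lambda\leqslant\ell t$ and $t\geqslant kn^{-2/3}$, the condition fails with probability at most $2e^{-t/(2\ell+1)}\leqslant\exp(-n^{1/10})$. Now average over $\G$ and $w$.
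\end{proof}

Fix such a choice for the rest of the argument.

\subsection{Good vertices and edges}
Let $\Sigma_w$ be the sum of $\st(w,I)/|I|$ over all cells and windows $I$. By Lemma~\ref{lem:stray},
\begin{equation}\label{eq:Sigma}
2^{-n}\sum_{w\in V}\Sigma_w=O(\ell^8k^{-1}\log n)\leqslant n^{-2/3}.
\end{equation}

Let $\nu_w$ be the number of windows $I$ with $B(w,I)=\emptyset$. By averaging, we may fix for each $w$ an integer $\sigma_w\in[\ell^4,2\ell^4]$ such that
\begin{equation}\label{eq:sigma}
\Pp\bigl(|\nu_w-\sigma_w|\leqslant2\ell^3\bigr)=O(1/\ell).
\end{equation}
We call $w$ \emph{solid} if $\nu_w\leqslant\sigma_w$.

Write $\rho_w$ for the proportion of the $n$ edges at $w$ which are open. If $w$ is not solid, then in some window all the open edges at $w$ are stray. So by~\eqref{eq:sample},
\begin{equation}\label{eq:notsolid}
\rho_w\leqslant2\Sigma_w+2n^{-2/3}\qquad\text{if $U_w$ holds and $w$ is not solid.}
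\end{equation}

Being solid is a random event. The next two notions, by contrast, are deterministic.

\begin{definition}
A vertex $w$ is \emph{good} if
\begin{enumerate}[(G1)]
\item $\E\Sigma_w\leqslant1/\ell$;
\item for every patch $Y$ containing $w$, the probability that some cell or window splits $Y$ is at most $1/\ell$;
\item $\Pp(U_w^c)\leqslant n^{-10}$.
\end{enumerate}
An edge of $Q_n$ is \emph{good} if both its ends are good, and the probability that it is open and has an end which is not solid is at most $1/\ell$.
\end{definition}

\begin{lemma}\label{lem:good}
All but a proportion $O(n^{-0.64})$ of the vertices of $Q_n$ are good, and the same is true of the edges.
\end{lemma}
\begin{proof}
We use Markov's inequality throughout. By~\eqref{eq:Sigma}, (G1) fails for a proportion at most $\ell n^{-2/3}\leqslant n^{-0.64}$ of the vertices. There are $O(n^{L-1})$ patches containing $0$, so by Lemma~\ref{lem:split}, (G2) fails for a proportion $O(n^{L-1}\ell^9/s)=O(1/n)$. By Lemma~\ref{lem:windows}, (G3) fails for a proportion at most $1/n$.

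By~\eqref{eq:Sigma}, \eqref{eq:notsolid} and Lemma~\ref{lem:windows}, the expected proportion of edges which are open and have a non-solid end is $O(n^{-2/3})$. So the proportion of edges which are not good is $O(\ell n^{-2/3}+n^{-0.64})$.
\end{proof}

\subsection{The dominant component at a good vertex}
Let $D(w)$ be the component of $\G$ containing more than half of $N(w)$, with $D(w):=\emptyset$ if there is none. Let $E_w$ be the event that
\begin{itemize}
\item $D(w)$ contains at least $(p-7/\ell)n$ neighbours of $w$, and
\item for every window $I$, some component of $\G[w+V_I^*]$ contains more than half of $N_I(w)$ and is contained in $D(w)$.
\end{itemize}

\begin{lemma}\label{lem:dominant}
If $w$ is good, then $\Pp(E_w)\geqslant1-2n^{-10}$.
\end{lemma}
\begin{proof}
For $I\subseteq[n]$, let $m(I)$ be the largest proportion of $N_I(w)$ lying in one component of $\G[w+V_I^*]$. If a cell $S$ does not split $\{w\}$, then all non-stray open edges from $w$ to $N_S(w)$ end in one component of $\G[w+V_S^*]$. So (G1) and (G2) give $\E\,m(S)\geqslant p-2/\ell$.

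The sets $w+V_S^*$ are disjoint for distinct cells $S$, so the variables $m(S)$ are independent. By Hoeffding's inequality, with probability at least $1-\ell^5e^{-2\ell}$ every window contains a cell $S$ with $m(S)\geqslant p-3/\ell$. Suppose that this and $U_w$ both hold, and let $I$ be a window.

For a cell $S\subseteq I$, each component of $\G[w+V_S^*]$ lies inside a component of $\G[w+V_I^*]$. So (b) gives $m(I)\geqslant p-5/\ell$. Take a component of $\G[w+V_I^*]$ attaining $m(I)$. By (a), the component of $\G$ containing it has at least $(p-7/\ell)n>n/2$ vertices in $N(w)$, and so equals $D(w)$.
\end{proof}

\begin{definition}
Two good vertices $x,y$ are \emph{linked} if
\[\Pp\bigl(D(x)=D(y)\neq\emptyset\bigr)\geqslant1-n^{-9}.\]
A good vertex $w$ is \emph{faulty} if $E_w$ fails, or if $D(w)\neq D(w')$ for some neighbour $w'$ linked to $w$.
\end{definition}

The expected number of faulty vertices is $O(n^{-8}2^n)$. Hence
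\begin{equation}\label{eq:faulty}
\text{whp there are at most $n^{-3/5}2^n$ faulty vertices.}
\end{equation}

\section{A nearly independent colouring}\label{sec:colouring}

\begin{lemma}\label{lem:colour}
Let $Y$ be a patch of good vertices and let $x\in Y$. There is a rule, depending only on the part of $\G$ within distance $n/\ell^5+L$ of $x$, which colours each solid vertex of $Y$ Red or Blue and leaves the others uncoloured, with the following properties. Write $r_w$ and $b_w$ for the probabilities that $w$ is Red and Blue respectively.
\begin{enumerate}[(i)]
\item Let $Y_1,Y_2\subseteq Y$ be disjoint. For $j=1,2$, let $A_j$ be an event determined by $\G[Y_j]$ and by the states (Red, Blue or uncoloured) of the vertices in $Y_j$. Then $\Pp(A_1\cap A_2)=\Pp(A_1)\Pp(A_2)+O(1/\ell)$.
\item With probability $1-O(1/\ell)$, no component of $\G[Y]$ contains both a Red and a Blue vertex.
\item We have $r_x\geqslant p-O(1/\ell)$, and $b_y\geqslant p-O(1/\ell)$ for every $y\in Y$ which is not linked to $x$.
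\item If $E_x$ holds, then every Red vertex lies in $D(x)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathcal I$ be the set of windows transversal to $Y$. Since $Y$ is connected, fewer than $L$ coordinates vary on it, so $\mathcal I$ omits fewer than $L$ windows. The sets $Y+V_I^*$ with $I\in\mathcal I$ are disjoint from each other and from $Y$.

For $y\in Y$ and $I\in\mathcal I$, let $R_y(I)$ be the component of $\G[Y+V_I^*]$ containing more than half of $N_I(y)$, or $\emptyset$ if there is none. Note that
\begin{equation}\label{eq:RD}
\text{if $E_y$ holds, then $\emptyset\neq R_y(I)\subseteq D(y)$ for all $I\in\mathcal I$.}
\end{equation}
Say that $I\in\mathcal I$ \emph{votes for} $w\in Y$ if $B(w,I)$ meets $R_x(I)$, and let $f_w$ be the number of votes for $w$. By averaging, we may fix an integer $\tau\in[\ell^5/3,2\ell^5/3]$ such that
\begin{equation}\label{eq:tau}
\Pp\bigl(|f_w-\tau|\leqslant4\ell^4\text{ for some }w\in Y\bigr)=O(1/\ell).
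\end{equation}
Colour a solid vertex $w$ Red if $f_w>\tau$ and Blue otherwise. Each window has at most $n/\ell^5$ elements, so this rule is local as claimed. Part (iv) follows from~\eqref{eq:RD}, since every vertex of $B(w,I)$ is connected to $w$.

\medskip\noindent\emph{Proof of (i).}
Partition $\mathcal I$ into $\mathcal I_1$ and $\mathcal I_2$ by independent fair coin tosses. For $w\in Y_j$, let $f_w'$ be twice the number of windows in $\mathcal I_j$ which vote for $w$. Let $\nu_w'$ be twice the number of $I\in\mathcal I_j$ with $B(w,I)=\emptyset$.

Given $\G$, these variables have variance at most $\ell^5$, and their means are $f_w$ and within $L$ of $\nu_w$ respectively. By Chebyshev's inequality, both are within $2\ell^3$ of $f_w$ and $\nu_w$ with probability $1-O(1/\ell)$. By~\eqref{eq:sigma} and~\eqref{eq:tau}, we may therefore fix a partition with the following property: with probability $1-O(1/\ell)$, no vertex of $Y_1\cup Y_2$ changes state when we use $f'_w,\nu'_w$ in place of $f_w,\nu_w$.

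Let $A_j'$ be the event $A_j$ evaluated with these new states. It is determined by the subgraph of $\G$ induced on
\[Y_j\cup\bigcup_{I\in\mathcal I_j}(Y+V_I^*).\]
These two vertex sets are disjoint, so $A_1'$ and $A_2'$ are independent. As $\Pp(A_j\triangle A_j')=O(1/\ell)$, part (i) follows.

\medskip\noindent\emph{Proof of (ii).}
Suppose no window splits $Y$, and let $w,w'$ be solid vertices in the same component of $\G[Y]$. If $I\in\mathcal I$ and both $B(w,I)$ and $B(w',I)$ are non-empty, then $I$ votes for both vertices or for neither. Hence $|f_w-f_{w'}|\leqslant\nu_w+\nu_{w'}\leqslant4\ell^4$. Now use~\eqref{eq:tau} and (G2).

\medskip\noindent\emph{Proof of (iii).}
Fix $w\in Y$. For $I\in\mathcal I$, let $X_I$ be the proportion of $N_I(w)$ which lies in $R_x(I)$. The $X_I$ are independent. Let $\xi=\xi_w$ be the largest number in $[0,1]$ with $\sum_{I}\Pp(X_I\geqslant\xi)\geqslant\tau$, so that $\sum_I\Pp(X_I>\xi)<\tau$. We first show that
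\begin{equation}\label{eq:xi}
p\leqslant r_w\xi+b_w(1-\xi)+O(1/\ell).
\end{equation}
By (G2), (G3), \eqref{eq:tau} and Chebyshev's inequality, all of the following hold with probability $1-O(1/\ell)$:
\begin{itemize}
\item $U_w$ occurs, no window splits $Y$, and $|f_w-\tau|>4\ell^4$;
\item at least $\tau-\ell^3$ windows $I\in\mathcal I$ have $X_I\geqslant\xi$, and at most $\tau+\ell^3$ have $X_I>\xi$.
\end{itemize}
Assume that they do. There are three cases.

If $w$ is Red, some window $I$ votes for $w$ and has $X_I\leqslant\xi$. As $I$ does not split $Y$, we have $B(w,I)\subseteq R_x(I)$. So every non-stray open edge from $w$ to $N_I(w)$ ends in $R_x(I)$. By (a), this gives $\rho_w\leqslant\xi+\Sigma_w+2/\ell$.

If $w$ is Blue, some window $I\in\mathcal I$ does not vote for $w$ and has $X_I\geqslant\xi$. Then no non-stray open edge from $w$ to $N_I(w)$ ends in $R_x(I)$, and so $\rho_w\leqslant1-\xi+\Sigma_w+2/\ell$.

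If $w$ is uncoloured, then $\rho_w\leqslant2\Sigma_w+2/\ell$ by~\eqref{eq:notsolid}.

Since $\E\rho_w\geqslant p$, taking expectations and using (G1) gives~\eqref{eq:xi}.

If $\xi\geqslant1/2$, then $r_w\xi+b_w(1-\xi)\leqslant r_w\xi+(1-r_w)(1-\xi)\leqslant\max(r_w,1/2)$. As $p\geqslant1/2+\delta$, it follows from~\eqref{eq:xi} that $r_w\geqslant p-O(1/\ell)$. Symmetrically, $\xi\leqslant1/2$ implies $b_w\geqslant p-O(1/\ell)$. It remains to locate $\xi_x$ and $\xi_y$.

For $w=x$, the event $E_x$ implies that $X_I>1/2$ for all $I\in\mathcal I$. So $\xi_x\geqslant1/2$ by Lemma~\ref{lem:dominant}.

Now let $w=y$ be a vertex not linked to $x$. The events $\{R_x(I)=R_y(I)\neq\emptyset\}$ for $I\in\mathcal I$ are independent. If their probabilities summed to at least $\ell^5/4$, one of them would occur with probability at least $1-e^{-\ell^5/4}$. Then $x$ and $y$ would be linked, by~\eqref{eq:RD} and Lemma~\ref{lem:dominant}. So the sum is less than $\ell^5/4$. If $E_y$ holds and $X_I\geqslant1/2$, then $R_x(I)$ meets $R_y(I)$ and hence equals it. Therefore
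\[\sum_{I\in\mathcal I}\Pp(X_I\geqslant1/2)\leqslant\ell^5/4+2n^{-10}\ell^5<\tau,\]
and $\xi_y<1/2$ as required.
\end{proof}

\begin{corollary}\label{cor:edge}
In the setting of Lemma~\ref{lem:colour}, let $w,w'\in Y$ be adjacent. Then
\[r_wb_{w'}+b_wr_{w'}\leqslant1-p+O(1/\ell).\]
If the edge $ww'$ is good, then also $r_wr_{w'}+b_wb_{w'}\geqslant p-O(1/\ell)$.
\end{corollary}
\begin{proof}
By (ii), outside an event of probability $O(1/\ell)$ the edge is closed whenever one end is Red and the other Blue. If the edge is good, then outside such an event it is also closed whenever an end is uncoloured. Now apply (i).
\end{proof}

\section{The upper bound on $p_{1,c}(\Z^d)$}\label{sec:upper}

\subsection{An inequality on the $4$-cycle}
The constant $p_0$ enters through the next lemma. It is a version of the optimisation in~\cite{FP} in which the four vertices may all have different colour distributions.

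\begin{lemma}\label{lem:square}
Let $p'\in(1/2,1]$. For $w\in\{x,x',y,y'\}$, let $r_w,b_w\geqslant0$ satisfy $r_w+b_w\leqslant1$. Suppose that $r_x>b_x$, $b_y>r_y$ and
\begin{align*}
r_xr_{x'}+b_xb_{x'}&\geqslant p', & r_xb_y+b_xr_y&\leqslant1-p',\\
r_yr_{y'}+b_yb_{y'}&\geqslant p', & r_{x'}b_{y'}+b_{x'}r_{y'}&\leqslant1-p'.
\end{align*}
Then $p'\leqslant p_0$.
\end{lemma}
\begin{proof}
Put $g_w:=r_w+b_w$. Put $h_w:=r_w-b_w$ for $w\in\{x,x'\}$, and $h_w:=b_w-r_w$ for $w\in\{y,y'\}$. The four inequalities become
\begin{align*}
g_xg_{x'}+h_xh_{x'}&\geqslant2p', & g_xg_y+h_xh_y&\leqslant2(1-p'),\\
g_yg_{y'}+h_yh_{y'}&\geqslant2p', & g_{x'}g_{y'}+h_{x'}h_{y'}&\leqslant2(1-p').
\end{align*}
Since $2p'>1$ and $h_x,h_y>0$, the left-hand column shows that $h_{x'},h_{y'}>0$. Consider the vectors
\[\mathbf u:=\bigl(\sqrt{g_xg_{x'}},\sqrt{h_xh_{x'}}\bigr),\qquad \mathbf v:=\bigl(\sqrt{g_yg_{y'}},\sqrt{h_yh_{y'}}\bigr).\]
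By Cauchy--Schwarz, the right-hand column gives $\mathbf u\cdot\mathbf v\leqslant2(1-p')$.

On the other hand, both vectors have length at least $\sqrt{2p'}$, and their first coordinates are at most $1$ and at least their second coordinates. So their angles with the first axis lie in $[\varphi,\pi/4]$, where $\cos\varphi=1/\sqrt{2p'}$. Hence
\[2(1-p')\geqslant\mathbf u\cdot\mathbf v\geqslant2p'\cos(\pi/4-\varphi)=\sqrt{p'}\bigl(1+\sqrt{2p'-1}\bigr).\]
The left-hand side is decreasing in $p'$ and the right-hand side is increasing. They are equal at $p'=p_0$, because $\sqrt{p_0}=\sqrt3-1$ and $\sqrt{2p_0-1}=2-\sqrt3$.
\end{proof}

\subsection{Joining up the dominant components}

\begin{lemma}\label{lem:iso}
Let $Z\subseteq V$ with $|Z|\leqslant2n^{-3/5}2^n$.
\begin{enumerate}[(i)]
\item The graph $Q_n-Z$ has a component of order $(1-o(1))2^n$.
\item For every $K>0$ there is $\alpha>0$ such that if $n$ is large and $F$ is a set of at most $K2^n$ edges, then $Q_n-Z-F$ has a component of order at least $\alpha2^n$.
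\end{enumerate}
\end{lemma}
\begin{proof}
The vertices of $Z$ contribute at most $2n^{-1/10}$ to the left-hand side of~\eqref{eq:Tal}.

(i) If $A$ is a union of components of $Q_n-Z$, no other vertices contribute. So $A$ has density $O(n^{-1/10})$ or $1-O(n^{-1/10})$. Adding components one at a time, we see that one of them has density $1-O(n^{-1/10})$.

(ii) Let $\alpha$ be small, and suppose that all components have density less than $\alpha$. Greedily form at least $1/(3\alpha)$ disjoint unions of components, each of density between $\alpha$ and $2\alpha$. One of these, $A$ say, meets at most $6K\alpha2^n$ edges of $F$. Every edge from $A$ to a vertex outside $A\cup Z$ belongs to $F$. So~\eqref{eq:Tal} gives
\[2n^{-1/10}+6K\alpha\geqslant\tfrac12c_0\alpha\sqrt{\log(1/(2\alpha))},\]
which is false if $\alpha$ is small in terms of $K$ and $n$ is large.
\end{proof}

\begin{proposition}\label{prop:main}
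Take $\delta=1/50$ and $L=4$. There is an absolute constant $C_0$ such that the following holds whp whenever $p\geqslant p_0+C_0/\ell$ and $\mu\in\M(Q_n)$. There are a component $D$ of $\G$ and a set $W$ of $(1-o(1))2^n$ vertices such that $E_w$ holds and $D(w)=D$ for all $w\in W$.
\end{proposition}
\begin{proof}
Let $Z_0$ be the set of vertices incident with fewer than $2n/3$ good edges. By Lemma~\ref{lem:good}, $|Z_0|\leqslant n^{-3/5}2^n$. All vertices outside $Z_0$ are good.

We claim that any two adjacent vertices $x,y\notin Z_0$ are linked. Suppose not. Choose a direction $i$, other than that of $xy$, such that the edges from $x$ to $x':=x+e_i$ and from $y$ to $y':=y+e_i$ are both good. Apply Lemma~\ref{lem:colour} to the patch $\{x,x',y,y'\}$ and the vertex $x$. By part (iii), $r_x>1/2$ and $b_y>1/2$. By Corollary~\ref{cor:edge}, the remaining hypotheses of Lemma~\ref{lem:square} hold with $p'=p-C_1/\ell$, for an absolute constant $C_1$. Taking $C_0>C_1$ gives a contradiction, and proves the claim.

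Let $Z$ consist of $Z_0$ and the faulty vertices. By~\eqref{eq:faulty} and Lemma~\ref{lem:iso}(i), whp $Q_n-Z$ has a component $W$ of order $(1-o(1))2^n$. Adjacent vertices of $W$ are linked and not faulty. So $E_w$ holds for all $w\in W$, and $D(w)$ is constant on $W$.
\end{proof}

\subsection{Renormalisation}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
The first inequality is~\eqref{eq:DFH}, and the second holds because $\Z^2\times Q_{d-2}$ is a subgraph of $\Z^d$. For the third we may assume that $d$ is large, by adjusting $C$. Put $n:=d-1$ and $p:=p_0+C_0/\ell$.

View $Q_n$ as two copies of $Q_{n-1}$ joined by a matching, and suppose the conclusion of Proposition~\ref{prop:main} holds. Each $w\in W$ has at least $(p-7/\ell)n-1$ neighbours in $D$ within its own copy. By double counting, $D$ contains at least $(p-o(1))2^{n-1}$ vertices of each copy, which is more than half.

Now let $\mu\in\M(\Z^2\times Q_{n-1})$. Declare an edge $zz'$ of $\Z^2$ open if the restriction of $\G_\mu$ to $\{z,z'\}\times Q_{n-1}\cong Q_n$ has a component containing more than half of each of $\{z\}\times Q_{n-1}$ and $\{z'\}\times Q_{n-1}$. This defines a $1$-ipm on $\Z^2$. By the previous paragraph, each edge is open with probability at least $0.9$. So by~\eqref{eq:BBW} there is almost surely an infinite open path in $\Z^2$.

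The components attached to two consecutive edges of this path each contain more than half of the same copy of $Q_{n-1}$, so they intersect. Hence $\G_\mu$ almost surely has an infinite component, and $p_{1,c}(\Z^2\times Q_{n-1})\leqslant p_0+C_0/\ell$.
\end{proof}

\section{The largest component in the hypercube}\label{sec:cube}

\subsection{Above $4-2\sqrt3$}
\begin{proof}[Proof of Theorem~\ref{thm:size}(i)]
For each good edge $e=xx'$, with an arbitrary choice of the end $x$, apply Lemma~\ref{lem:colour} to $Y=\{x,x'\}$. Let $\chi_e$ be the number of Red ends of $e$ in this colouring. Since $b_w\leqslant1-r_w$, Corollary~\ref{cor:edge} gives
\[(2r_x-1)(2r_{x'}-1)\geqslant2p-1-o(1).\]
As $r_x>1/2$, both factors are positive. By the AM--GM inequality,
\[\E\chi_e=r_x+r_{x'}\geqslant1+\sqrt{2p-1}-o(1)=2\theta-o(1).\]

The variables $\chi_e$ and $\chi_{e'}$ are independent when $e$ and $e'$ are at distance at least $n/4$, and this is the case for all but a proportion $o(1)$ of pairs. By Lemma~\ref{lem:good} and Chebyshev's inequality, whp $\sum_e\chi_e\geqslant(2\theta-o(1))n2^{n-1}$.

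Let $D$ and $W$ be as in Proposition~\ref{prop:main}. All but a proportion $o(1)$ of the edges have both ends in $W$. For such a good edge, Lemma~\ref{lem:colour}(iv) gives $|e\cap D|\geqslant\chi_e$. Hence whp
\[n|D|=\sum_{e\in E(Q_n)}|e\cap D|\geqslant(\theta-o(1))n2^n.\qedhere\]
\end{proof}

\subsection{A construction up to $4-2\sqrt3$}
The measure below is a variant of those in~\cite{DFH} and~\cite{FP}.

\begin{proof}[Proof of Theorem~\ref{thm:size}(ii)]
Set $q:=\sqrt p$, $a:=(1-p)/q$ and $b:=\sqrt{2p-1}/q$. Then $a^2+b^2=p$, and
\[(a+b)^2=p+\frac{2(1-p)\sqrt{2p-1}}{p}\leqslant1,\]
because $p\leqslant p_0$ is equivalent to $2\sqrt{2p-1}\leqslant p$.

Split $Q_n$ into a left and a right copy of $Q_{n-1}$, and give the vertices independent states. A left vertex is Red with probability $a$, Blue with probability $b$, and uncoloured otherwise. A right vertex is Blue with probability $q$ and uncoloured otherwise. An edge inside a copy is open if its ends are both Red or both Blue. An edge between the copies is open unless it joins a Red vertex to a Blue one. This is a $1$-ipm, and every edge is open with probability $p$, since $a^2+b^2=q^2=1-aq=p$.

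Uncoloured vertices have degree one, so no component contains both colours. Hence a component with more than two vertices lies either among the Red vertices and their uncoloured partners, or among the Blue vertices and theirs. By the law of large numbers, whp these two sets have densities within $o(1)$ of
\[\frac{a(2-q)}2\qquad\text{and}\qquad\frac{b(2-q)+q(2-a-b)}2=\frac{1-q}{q}\sqrt{2p-1}+q-\frac{1-p}2\]
respectively. As $a\leqslant1/\sqrt2\leqslant q$, the first is less than $1/2$, and $(1-q)/q\leqslant\sqrt2-1$. Finally, $q-(1-p)/2$ is increasing in $p$ and equals $1/2$ at $p=p_0$.
\end{proof}

\subsection{The threshold for a giant component}
For $p\leqslant p_0$, adjacent good vertices need not be linked. We show that the exceptions amount to a bounded number of edges per vertex.

\begin{proof}[Proof of Theorem~\ref{thm:giant}]
Write $p=1/2+\delta$, and take $\varepsilon:=\delta/3$ and $L:=2+2\lceil1/\varepsilon\rceil$. For adjacent good vertices $x,z$, let $A_{x,z}$ be the event that $xz$ is open and $z$ is solid. For each good $x$, build a set $T_x$ of good neighbours of $x$ by adding them one at a time, for as long as some addition increases $\Pp(\bigcup_{z\in T_x}A_{x,z})$ by more than $\varepsilon$. Then $|T_x|\leqslant1/\varepsilon$, and
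\begin{equation}\label{eq:greedy}
\Pp\Bigl(A_{x,y}\setminus\bigcup_{z\in T_x}A_{x,z}\Bigr)\leqslant\varepsilon\qquad\text{for every good neighbour $y$ of $x$.}
\end{equation}
Let $F$ be the set of all edges $xz$ with $z\in T_x$, so that $|F|\leqslant2^n/\varepsilon$.

We claim that if $xy\notin F$ is an edge with good ends, then $x$ and $y$ are linked. Suppose not. The sets $Y_1:=\{x\}\cup T_x$ and $Y_2:=\{y\}\cup T_y$ are disjoint, since $xy\notin F$ and $Q_n$ has no triangles. Apply Lemma~\ref{lem:colour} to the patch $Y_1\cup Y_2$ and the vertex $x$.

Say that $x$ has type $1$ if it is Red, type $2$ if it is not Red but has an open edge to a Blue vertex of $T_x$, and type $3$ otherwise. Define the type of $y$ in the same way, using $T_y$ and interchanging the colours. Let $a_i$ and $a_i'$ be the probabilities that $x$ and $y$ respectively have type $i$. By Lemma~\ref{lem:colour}(iii), $a_1,a_1'\geqslant1/2$.

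Discard the exceptional event of Lemma~\ref{lem:colour}(ii), and the events in~\eqref{eq:greedy} for $(x,y)$ and $(y,x)$. These have total probability at most $2\varepsilon+o(1)$. Suppose that $xy$ is open. If $y$ has type $1$, then $y$ is solid, so $x$ has an open edge to a solid vertex $z\in T_x$. As $y$ is Blue, $z$ is Blue and $x$ is not Red, so $x$ has type $2$. Likewise, if $x$ has type $1$ then $y$ has type $2$. Moreover $x$ and $y$ cannot both have type $2$. By Lemma~\ref{lem:colour}(i), it follows that
\[p\leqslant\bigl(a_1a_2'+a_2a_1'+a_2a_3'+a_3a_2'+a_3a_3'\bigr)+2\varepsilon+o(1).\]
For fixed $a_1$ and $a_1'$, the bracket is affine in each of the pairs $(a_2,a_3)$ and $(a_2',a_3')$. So it is at most the largest of its four extreme values
\[a_1(1-a_1')+a_1'(1-a_1),\qquad1-a_1,\qquad1-a_1',\qquad(1-a_1)(1-a_1').\]
Each of these is at most $1/2$. Thus $p\leqslant1/2+2\varepsilon+o(1)$, a contradiction which proves the claim.

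Let $Z$ be the set of vertices which are faulty or not good. By Lemma~\ref{lem:good}, \eqref{eq:faulty} and Lemma~\ref{lem:iso}(ii), whp $Q_n-Z-F$ has a component $W$ of order at least $\alpha2^n$, where $\alpha=\alpha(p)>0$. By the claim, $D(w)$ is the same component $D$ for all $w\in W$. Each $w\in W$ has more than $n/2$ neighbours in $D$, so $|D|\geqslant\alpha2^n/2$.

For completeness, here is the known reason~\cite{BB,BJSS} why $1/2$ cannot be lowered. Colour the vertices of Hamming weight $0$ modulo $4$ Red and those of weight $2$ modulo $4$ Blue. Colour the others independently and uniformly at random, and open the monochromatic edges. Every edge is open with probability $1/2$, and every component lies within three consecutive levels of $Q_n$.
\end{proof}

\section{Open problems}\label{sec:open}
Our colourings are only approximately independent, and in any fixed dimension this leaves a positive error term in Theorem~\ref{thm:main}. We have not tried to optimise the exponent $1/50$. Removing the error altogether would answer the following.

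\begin{problem}[Falgas-Ravry and Pfenninger~\cite{FP}]
Is $p_{1,c}(\Z^d)=4-2\sqrt3$ for all sufficiently large $d$?
\end{problem}

The answer is negative for $d=2$, where $0.555\leqslant p_{1,c}(\Z^2)\leqslant0.8457$ by~\cite{BJSS}. Our methods say nothing about that case.

On the hypercube, Theorem~\ref{thm:size}(i) and the two-state measure determine the guaranteed density of the largest component for $p>p_0$. For $1/2<p\leqslant p_0$ we only know that it is positive and strictly less than $\theta(p)$.

\begin{problem}
For fixed $p\in(1/2,4-2\sqrt3]$, determine the supremum of those $c$ such that every $\mu\in\M(Q_n)$ whp has a component of order at least $c2^n$.
\end{problem}

\end{document}
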